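\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hgt}{{\rm ht}}

\begin{document}

\title{Lattice points in shifted balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{lattice points, Diophantine exponents, theta sums, Kloosterman sums}
\subjclass[2020]{Primary 11P21, 11J13, 11L05}

\begin{abstract}
For a ball of radius $R$ and fixed centre $\alpha\in\R^d$, $d\geq 4$, the lattice point remainder is shown to be $O(R^{d/2-\delta})$ for some $\delta>0$ if and only if the simultaneous Diophantine exponent of $\alpha$ is less than $2/(d-4)$. This is smaller than the square root of the volume by a power. For algebraic centres in general position every $\delta<1/(2d+8)$ is admissible. The proof uses Kloosterman sums and a gap principle for integral points on a quadric.
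\end{abstract}

\maketitle

\section{Introduction}

In many counting problems the square root of the main term is the natural limit for the error term. It is the size of the fluctuations of a random set, and it is where the circle method stops once absolute values are taken on the minor arcs. A lattice is more rigid than a random set. When its points are counted in a large body, the error comes only from the boundary, and in the absence of arithmetic coincidences one expects it to be about the square root of the \emph{surface area}. In high dimensions even the first step in this direction, to get below the square root of the \emph{volume}, is out of reach of the classical methods.

Let $d\geq 4$, let $\alpha\in\R^d$, and let $V_d$ be the volume of the unit ball. We write
$$P(R)=\#\{v\in\Z^d : |v-\alpha|\leq R\}-V_dR^d,\qquad \sigma(\alpha)=\limsup_{R\to\infty}\frac{\log|P(R)|}{\log R}.$$
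For $\alpha=0$ it is classical that $\sigma(\alpha)=d-2$, because many lattice points lie on one sphere; see \cite{IKKN} for a survey. An irrational centre destroys these multiplicities. How thoroughly it does so is measured by the exponent
$$\omega(\alpha)=\sup\{w : \|q\alpha\|\leq q^{-w}\text{ for infinitely many }q\in\mathbb{N}\}\in[1/d,\infty],$$
where $\|\cdot\|$ is the distance to $\Z^d$. The dependence of $\sigma(\alpha)$ on $\omega(\alpha)$ is the ``problem of centres'' studied by Nov\'ak \cite{No}. The estimates
\begin{equation}\label{classical}
d-2-\frac{1}{\omega(\alpha)}\leq\sigma(\alpha)\leq\max\Big(d-2-\frac{1}{\omega(\alpha)},\ \frac d2\Big)
\end{equation}
belong to this classical theory. They drop out of our arguments, but we claim no novelty for them. They determine $\sigma(\alpha)$ when $\alpha$ is very well approximable. For all other centres, and hence for almost all centres, the upper bound stops at $d/2$.

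The same exponent $d/2$ appears in the theorems of Jarn\'ik \cite{Ja} on almost all diagonal ellipsoids and of Schmidt \cite{Sc1} on almost all lattices; for arbitrary ellipsoids see \cite{BG,Go}. Much better bounds hold on average. Kendall \cite{Ke} showed that $P(R)$ is $O(R^{(d-1)/2})$ in mean square over $\alpha$. Bleher and Bourgain \cite{BB} and Kang and Sobolev \cite{KS} found the same order of magnitude in mean square over $R$, for fixed $\alpha$ satisfying suitable Diophantine conditions; see also \cite{HKKL}. This suggests that $\sigma(\alpha)=(d-1)/2$ for typical $\alpha$. However, we know of no published pointwise bound with an exponent below $d/2$ for any centre in any dimension $d\geq4$.

In this paper we determine exactly which centres admit such a bound. It turns out that the lower bound in \eqref{classical} is the only obstruction.

\begin{theorem}\label{thm1}
Let $d\geq 4$ and $\alpha\in\R^d$. Then
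$$\sigma(\alpha)<\frac d2\quad\text{if and only if}\quad \frac{1}{\omega(\alpha)}>\frac{d-4}{2}.$$
In all other cases $\sigma(\alpha)=d-2-1/\omega(\alpha)$.
\end{theorem}

For $d=4$ the condition just says that $\omega(\alpha)$ is finite. The new part of Theorem \ref{thm1} is the strict inequality, which we prove in the following quantitative form.

\begin{theorem}\label{thm2}
Let $d\geq 4$, $\nu>(d-4)/2$ and $c_0>0$, and suppose that
\begin{equation}\label{dio}
\|q\alpha\|\geq c_0\,q^{-1/\nu}\quad\text{for all }q\in\mathbb{N}.
\end{equation}
Then $P(R)\ll R^{d/2-\delta+\varepsilon}$ for $R\geq1$ and every $\varepsilon>0$, where
\begin{equation}\label{delta}
\delta=\frac{1}{2d+8}\ \text{ if }\nu\geq d-1,\qquad \delta=\frac{\nu\,(\nu-(d-4)/2)}{(d+8)(\nu+1)(\nu+3)}\ \text{ if }\nu<d-1.
\end{equation}
\end{theorem}

The first case contains almost all $\alpha$, and also explicit centres such as $(2^{1/(d+1)},\ldots,2^{d/(d+1)})$. The saving is small, and the expected exponent $(d-1)/2$ remains open. For algebraic centres, Schmidt's theorem \cite{Sc2} turns the criterion into linear algebra.

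\begin{cor}\label{cor3}
Let $d\geq4$, let $\alpha_1,\ldots,\alpha_d$ be real algebraic numbers, and let $r+1$ be the dimension of the $\Q$-span of $1,\alpha_1,\ldots,\alpha_d$. Then $\sigma(\alpha)<d/2$ if and only if $2r>d-4$. If $r=d$, then
$$P(R)\ll_{\alpha,\varepsilon} R^{\frac d2-\frac{1}{2d+8}+\varepsilon}.$$
\end{cor}

We describe informally where the saving comes from. Let $\theta(x)$ be the sum of $e(x|v-\alpha|^2)$ over $|v|\ll R$, with a smooth cutoff. Up to smoothing, $P(R)$ is a sum of integrals
\begin{equation}\label{sketch}
\frac1X\int_{|x|\asymp X}\theta(x)e(-R^2x)\dd x
\end{equation}
over dyadic $X$ between $1/R$ and a large power of $R$. The typical size of $\theta(x)$ really is $R^{d/2}$, so we need cancellation between different Farey arcs. We obtain it from two different symmetries.

If $X$ is at most a small power of $R$, we pass to the dual lattice, where the squared lengths $m=|n|^2$ are integers. Van der Corput's inequality for the shifts $m\mapsto m+h$ leads to a shifted convolution problem, which Kloosterman's method solves with a power saving.

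For larger $X$ we use the shifts $x\mapsto x+M$, $M\in\Z$. They preserve the Farey dissection, but they change $\theta$. The correlation of $\theta(x+M)$ with $\theta(x)$ is supported on difference vectors $u$ for which $\langle u,\alpha\rangle$ is close to an integer, and we have to show that this condition removes the expected proportion of them. By positivity we may complete a sum over reduced residues to a sum over all residues. The non-zero frequencies then survive only if a divisibility condition holds, and the heart of the matter is that this is rare.

\begin{theorem}\label{thm4}
Suppose that \eqref{dio} holds for some $\nu>0$. Let $Q\geq1$, $\eta>0$, and let $k,\ell$ be non-zero integers with $|k|,|\ell|\leq K$. Then the number of $(q,p,p')\in\Z\times\Z^d\times\Z^d$ with
\begin{equation}\label{system}
1\leq q\leq Q,\quad |p-q\ell\alpha|\leq\eta,\quad |p'-qk\alpha|\leq\eta,\quad q\mid\langle p,p'\rangle
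\end{equation}
is $\ll (1+\eta)^{2d+2}(1+K\eta)^d(KQ)^{1/(\nu+1)}$.
\end{theorem}

For $\eta\asymp1$ one expects about $Q$ solutions without the last condition in \eqref{system}, so this is a power saving when $K$ is small.

The numbers $|v-\alpha|^2$ are the eigenvalues of the operator $(-i\nabla-\alpha)^2$ on $\R^d/2\pi\Z^d$. Marklof \cite{Ma1} proved that, under Diophantine conditions, their pair correlation is that of a Poisson process. Theorem \ref{thm2} shows that at \emph{every} large energy their counting function nevertheless fluctuates less than that of a Poisson process. It also gives Weyl's law in all very short intervals.

\begin{cor}\label{cor5}
Let $d\geq4$ and $\omega(\alpha)<1/(d-1)$. Then, as $\lambda\to\infty$,
$$\#\{v\in\Z^d:\lambda<|v-\alpha|^2\leq\lambda+\Delta\}\sim\frac d2V_d\lambda^{d/2-1}\Delta$$
uniformly for $\lambda^{1-\frac d4-\frac1{4d+16}+\varepsilon}\leq\Delta\leq1$.
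\end{cor}

Some of our tools have close relatives in the literature. The mean square bounds in Lemma \ref{moments}, and the use of a Diophantine condition to control the contribution of the cusp, are of the type introduced by Marklof \cite{Ma1,Ma2}. Str\"ombergsson and Vishe \cite{SV} used Kloosterman sums to make the underlying equidistribution effective, and Lemma \ref{shifted} is in the same spirit. Theorem \ref{thm4} is a variant of the simplex lemma for rational points on quadrics, cf.\ \cite{KdS}. We give full proofs of all these statements.

\section{Basic notation}

Throughout, $d\geq4$ and $\alpha$ are fixed and $R$ is large. We fix $\nu\geq0$ such that \eqref{dio} holds, with the convention that \eqref{dio} is void for $\nu=0$. By Dirichlet's theorem $\nu\leq d$. Implied constants may depend on $d,\alpha,\nu,c_0$, on the small number $\varepsilon>0$, whose value may change from line to line, and on the large number $A$. A quantity is \emph{negligible} if it is $O(R^{-A})$ for every $A$. We write $e(x)=e^{2\pi ix}$ and $\widehat g(\xi)=\int g(y)e(-\langle y,\xi\rangle)\dd y$. Sums over the letter $\Lambda$ run over $\frac12,1,2,4,\ldots$

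Put
$$\gamma=\nu-\frac{d-4}{2},\qquad \kappa=\max(0,d-1-\nu).$$
For $\gamma>0$ let $\delta$ be as in \eqref{delta}, and for $\gamma\leq0$ let $\delta=\gamma$. We need a differencing parameter $H$ and a truncation parameter $L$, which we choose as follows:
\begin{equation*}
\begin{array}{llll}
\text{(i)} & \gamma\leq0: & H=1, & L=0;\\[2pt]
\text{(ii)} & \gamma>0,\ \nu<d-1:\ & H=\lfloor R^{\frac{\nu}{(\nu+1)(d+8)}}\rfloor,\ & L=H^{\frac1{\nu+3}};\\[2pt]
\text{(iii)} & \nu\geq d-1: & H=\lfloor R^{\frac1{d+4}}\rfloor, & L=R^2.
\end{array}
\end{equation*}
In all three cases
\begin{equation}\label{par1}
\sum_{L/2<\Lambda\leq HR^{1+\varepsilon}}\Lambda^{-\gamma}\ll R^{-\delta+\varepsilon},
\end{equation}
the sum being empty in case (iii). In cases (ii) and (iii) we have
\begin{equation}\label{par2}
L\geq1,\qquad L^{\kappa}H^{-1}\ll R^{-2\delta},\qquad H^{d+1}(HR)^{1/(\nu+1)}\leq R.
\end{equation}
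Indeed, in case (ii) we have $L^\kappa/H=L^{-2\gamma}$. The last inequality is equivalent to $H^{(d+1)(\nu+1)+1}\leq R^\nu$. This is clear in case (ii), and follows from $3\nu\geq d+2$ in case (iii).

Fix a smooth function $f:\R^d\to[0,1]$ that equals $1$ on $|y|\leq2$ and vanishes for $|y|\geq3$. For a parameter $Y$ with
\begin{equation}\label{Yrange}
2\leq Y\leq HR^{1+\varepsilon}
\end{equation}
we define the two theta sums
\begin{equation*}
\begin{split}
\theta(x)&=\sum_{v\in\Z^d}f\Big(\frac{v-\alpha}{R}\Big)e(x|v-\alpha|^2),\\
\Theta(x)&=\sum_{n\in\Z^d}f\Big(\frac nY\Big)e(x|n|^2+\langle n,\alpha\rangle).
\end{split}
\end{equation*}
The second has period $1$, and for $m\leq4Y^2$ its $m$-th Fourier coefficient is the real number
$$r(m)=\sum_{|n|^2=m}e(\langle n,\alpha\rangle).$$

For $q\in\mathbb{N}$ and $t,x\in\R$ let
$$\Lambda_Y(q,t)=\Big(\frac{q^2}{Y^2}+q^2t^2Y^2\Big)^{-1/2},\qquad \hgt_Y(x)=\max_{q\geq1,\,a\in\Z}\Lambda_Y\Big(q,x-\frac aq\Big).$$
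The maximum is attained at a reduced fraction. The function $\hgt_Y$ has period $1$, and $1/2\leq\hgt_Y(x)\leq Y$ by Dirichlet's theorem. Note that
\begin{equation}\label{arc}
\Lambda_Y(q,t)\geq\Lambda\quad\Longrightarrow\quad q\leq \frac Y\Lambda,\quad |t|\leq\frac1{qY\Lambda}.
\end{equation}
We use the same notation with $R$ in place of $Y$. We write $\theta=\theta^\sharp+\theta^\flat$, where $\theta^\sharp$ is the restriction of $\theta$ to the set $\hgt_R(x)>L$. Similarly $\Theta=\Theta^\sharp+\Theta^\flat$, where $\Theta^\sharp$ is the restriction of $\Theta$ to $\hgt_Y(x)>L$. The functions $\theta^\flat,\Theta^\flat$ vanish in case (i), and $\theta^\sharp,\Theta^\sharp$ vanish in case (iii).

Finally, for $\Lambda>0$ and $\xi\in\R^d$ let
$$E(\Lambda,\xi)=\Lambda^{d/2}\sum_{j\in\Z^d}(1+\Lambda|\xi-j|)^{-3d}.$$
This changes by a bounded factor when $\Lambda$ does, and we have
\begin{equation}\label{Ebound}
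E(\Lambda,\xi)\ll\begin{cases}\Lambda^{d/2}(1+\Lambda\|\xi\|)^{-3d},&\Lambda\geq1/2,\\ \Lambda^{-d/2},&\Lambda\leq1/2.\end{cases}
\end{equation}

\section{Auxiliary results}

Apart from Theorem \ref{thm4}, the Diophantine condition enters only through our first lemma.

\begin{lemma}\label{bohr}
For $N,\eta>0$, $\Lambda\geq1/2$ and $s\in\{1,2\}$ we have
$$\#\{1\leq n\leq N:\|n\alpha\|\leq\eta\}\ll N\eta^\nu,\qquad \sum_{1\leq n\leq N}E(\Lambda,n\alpha)^s\ll N\Lambda^{sd/2-\nu}.$$
\end{lemma}

\textbf{Proof.} The first bound is trivial for $\nu=0$. For $\nu>0$, any two distinct integers $n\geq0$ with $\|n\alpha\|\leq\eta$ differ by at least $(c_0/2\eta)^\nu$, and $n=0$ is one of them. This gives the first bound. The second follows from the first and \eqref{Ebound} by a dyadic decomposition of $1+\Lambda\|n\alpha\|$, since $\nu<3d$. \hfill$\square$\\

For $(a,q)=1$ and $j\in\Z^d$ let
$$G(a,j;q)=\sum_{z\in(\Z/q\Z)^d}e\Big(\frac{a|z|^2+\langle j,z\rangle}{q}\Big).$$
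Let $\bar a$ be the inverse of $a$ modulo $q$. In a product of two such sums, with variables $z$ and $z'$, we substitute $z=z'+\bar au$ and sum over $z'$. This gives
\begin{equation}\label{gauss}
G(a,j;q)\overline{G(a,j';q)}=q^d\sum_{\substack{u\in(\Z/q\Z)^d\\2u\equiv j'-j\ ({\rm mod}\ q)}}e\Big(\frac{\bar a(|u|^2+\langle j,u\rangle)}{q}\Big).
\end{equation}
The sum has at most $2^d$ terms, and its range does not depend on $a$. In particular $G(a,j;q)\ll q^{d/2}$.

\begin{lemma}\label{transform}
Let $x=a/q+t$ with $(a,q)=1$. There are numbers $F_j(q,t)$, independent of $a$, such that
\begin{equation}\label{poisson}
\begin{split}
\Theta(x)&=\sum_{j\in\Z^d}G(a,j;q)F_j(q,t),\\
\sum_{j\in\Z^d}|F_j(q,t)|&\ll (Y/q)^{d/2}E(\Lambda_Y(q,t),q\alpha).
\end{split}
\end{equation}
Moreover,
\begin{equation}\label{pointwise}
\Theta(x)\ll Y^{d/2}E(\Lambda_Y(q,t),q\alpha),\qquad\theta(x)\ll R^{d/2}E(\Lambda_R(q,t),2a\alpha).
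\end{equation}
\end{lemma}

\textbf{Proof.} Let $F(s,\zeta)=\int f(y)e(s|y|^2+\langle y,\zeta\rangle)\dd y$ and $T=(1+s^2)^{1/2}$. Trivially $F\ll1$, and Parseval's formula gives $|F|\leq|2s|^{-d/2}\|\widehat f\|_1$. If $|\zeta|\geq12T$, the gradient of the phase has length at least $|\zeta|/2$ on the support of $f$, and partial integration gives $F\ll|\zeta|^{-4d}$. Hence in all cases
\begin{equation}\label{Fbound}
F(s,\zeta)\ll T^{-d/2}(1+|\zeta|/T)^{-3d}.
\end{equation}
Poisson summation in residue classes modulo $q$ gives the identity in \eqref{poisson} with
$$F_j(q,t)=(Y/q)^dF\big(tY^2,\,Y(q\alpha-j)/q\big).$$
For $s=tY^2$ we have $\Lambda_Y(q,t)=Y/(qT)$. So \eqref{Fbound} implies the bound in \eqref{poisson}, and with it the first bound in \eqref{pointwise}.

For $\theta$ we write
$$x|v-\alpha|^2=\frac aq|v|^2-\frac{\langle v,2a\alpha\rangle}{q}+t|v-\alpha|^2+\frac aq|\alpha|^2.$$
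The same computation shows that
$$|\theta(x)|\leq (R/q)^d\sum_{j\in\Z^d}|G(a,j;q)|\,\big|F\big(tR^2,\,-R(2a\alpha+j)/q\big)\big|,$$
and we apply \eqref{Fbound} again. \hfill$\square$

\begin{lemma}\label{moments}
Let $X\geq1$, assume \eqref{Yrange}, and put $U=R/Y$. Then
\begin{equation}\label{L1}
\frac1X\int_{X\leq|x|\leq4X}|\theta^\sharp|\dd x\ll R^{d/2-\delta+\varepsilon},\qquad\frac1U\int_{U/8}^{U}|\Theta^\sharp|\dd x\ll Y^{d/2}R^{-\delta+\varepsilon}.
\end{equation}
In cases {\rm (ii)} and {\rm (iii)} we have
\begin{equation}\label{L2}
\frac1X\int_{X\leq|x|\leq4X}|\theta^\flat|^2\dd x\ll R^dL^\kappa,\qquad\int_0^1|\Theta^\flat|^2\dd x\ll Y^dL^\kappa.
\end{equation}
\end{lemma}

\textbf{Proof.} Let $s\in\{1,2\}$, and consider those $x$ with $X\leq|x|\leq4X$ and $\Lambda\leq\hgt_R(x)<2\Lambda$. By \eqref{arc}, the fraction $a/q$ at which the height is attained satisfies $q\leq R/\Lambda$ and $|x-a/q|\leq1/(qR\Lambda)$. In particular $0<|a|\leq5qX$. By \eqref{pointwise} and Lemma \ref{bohr}, these $x$ contribute
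\begin{equation}\label{layer}
\ll\frac{R^{sd/2}}{X}\sum_{q\leq R/\Lambda}\frac1{qR\Lambda}\sum_{0<|a|\leq5qX}E(\Lambda,2a\alpha)^s\ll R^{sd/2}\Lambda^{sd/2-2-\nu}
\end{equation}
to $X^{-1}\int|\theta|^s$.

Next consider $x\in[U/8,U]$ with $\Lambda\leq\hgt_Y(x)<2\Lambda$. The corresponding fraction satisfies $|qx-a|\leq2/Y=2U/R$, so that $0<a\leq2qU$. These $x$ contribute
\begin{equation}\label{layer2}
\ll\frac{Y^{sd/2}}{U}\sum_{q\leq Y/\Lambda}\frac{qU}{qY\Lambda}E(\Lambda,q\alpha)^s\ll Y^{sd/2}\Lambda^{sd/2-2-\nu}
\end{equation}
to $U^{-1}\int|\Theta|^s$. The same bound holds for the integral over a full period, where each $q$ comes with at most $q$ numerators.

For $s=1$ the exponent of $\Lambda$ in \eqref{layer} and \eqref{layer2} is $-\gamma$, and \eqref{par1} gives \eqref{L1}. For $s=2$ it is at most $\kappa-1$, and summing over $\Lambda\leq L$ gives \eqref{L2}. \hfill$\square$

\section{Kloosterman sums and low frequencies}

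We use Weil's bound $|S(h,n;q)|\leq\tau(q)q^{1/2}(h,n,q)^{1/2}$ for the classical Kloosterman sum \cite[Corollary 11.12]{IK}. By completion it implies
\begin{equation}\label{weil}
\sum_{\substack{(a,q)=1\\ \bar a\in\mathcal I}}e\Big(\frac{n\bar a-ha}{q}\Big)\ll Nq^{1/2+\varepsilon}(h,q)^{1/2},
\end{equation}
uniformly in $n\in\Z$, whenever $\mathcal I\subseteq\Z/q\Z$ is a union of $N$ intervals. For $h\in\Z$ and $t\in\R$ define
$$\mathcal K(h,t)=\int_0^1\Theta^\flat(x+t)\overline{\Theta^\flat(x)}e(-hx)\dd x.$$

\begin{lemma}\label{shifted}
Let $J,T\geq1$. Put $b=2$ in case {\rm (ii)} and $b=0$ in case {\rm (iii)}. Then
$$\sum_{1\leq h\leq J}\ \sup_{|t|\leq T/Y^2}|\mathcal K(h,t)|\ll JT^{d/2+b}L^\kappa Y^{d-1/2+\varepsilon}.$$
\end{lemma}

\textbf{Proof.} We use the Farey dissection of order $Q=\lfloor Y\rfloor$. The arc belonging to $a/q$ consists of the points $a/q+\beta$ with
$$-\frac1{q(q+q_1)}\leq\beta<\frac1{q(q+q_2)},$$
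where $q_1,q_2\in(Q-q,Q]$ are determined by $q_1\equiv-q_2\equiv\bar a$ (mod $q$). In particular $|\beta|\leq1/(qY)$. Thus
\begin{equation}\label{farey}
\mathcal K(h,t)=\sum_{q\leq Y}\int_{|\beta|\leq\frac1{qY}}\sum_{a\in\mathcal A}\Theta\Big(\frac aq+\beta+t\Big)\overline{\Theta\Big(\frac aq+\beta\Big)}e\Big(-\frac{ha}q-h\beta\Big)\dd\beta,
\end{equation}
where $\mathcal A=\mathcal A(q,\beta,t)$ is the set of reduced residues $a$ such that $a/q+\beta$ lies on the arc of $a/q$ and
\begin{equation}\label{twoheights}
\hgt_Y(a/q+\beta)\leq L,\qquad\hgt_Y(a/q+\beta+t)\leq L.
\end{equation}

We claim that $\mathcal A$ is defined by a condition $\bar a\in\mathcal I$, where $\mathcal I$ is a union of $O(T^b)$ intervals. The arc condition restricts $\bar a$ to one interval, and in case (iii) the conditions \eqref{twoheights} are void. In case (ii) let $s\in\{\beta,\beta+t\}$, so that $qY|s|\leq2T$. Writing $n=aq'-a'q$, we see that $\hgt_Y(a/q+s)>L$ if and only if there are integers $q'\geq1$ and $n$ with
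$$q'\equiv n\bar a\ ({\rm mod}\ q),\qquad\frac{q'^2}{Y^2}+Y^2\Big(q's+\frac nq\Big)^2<\frac1{L^2}.$$
The inequality does not involve $a$. As $L\geq1$, it forces $|n|\leq3T$, and for each $n$ its solutions $q'\geq1$ form an interval. The set of $\bar a$ for which $n\bar a$ lies in a given interval modulo $q$ is a union of $O(1+|n|)$ intervals. This proves the claim.

We now insert \eqref{poisson} for both theta sums in \eqref{farey}, and sum over $a$ by means of \eqref{gauss} and \eqref{weil}. Put $\Lambda_1=\Lambda_Y(q,\beta)$ and $\Lambda_2=\Lambda_Y(q,\beta+t)$. The set $\mathcal A$ is empty unless $\Lambda_1,\Lambda_2\leq L$, and so
\begin{equation}\label{afterweil}
\mathcal K(h,t)\ll T^bY^{d+\varepsilon}\sum_{q\leq Y}q^{1/2}(h,q)^{1/2}\int_{\substack{|\beta|\leq1/(qY)\\ \Lambda_1,\Lambda_2\leq L}}E(\Lambda_1,q\alpha)E(\Lambda_2,q\alpha)\dd\beta.
\end{equation}
In this range $\Lambda_1\geq1/2$ and $\Lambda_2\geq1/(3T)$. Let
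$$B(q)=1+\sum_{\Lambda\leq\min(L,Y)}\Lambda^{-1}E(\Lambda,q\alpha)^2.$$
By \eqref{arc}, the integral of $E(\Lambda_1,q\alpha)^2$ over the range in \eqref{afterweil} is $\ll B(q)/(qY)$. The integral of $E(\Lambda_2,q\alpha)^2$ is $\ll T^dB(q)/(qY)$, where we use \eqref{Ebound} for the part with $\Lambda_2<1/2$. By the Cauchy--Schwarz inequality,
$$\mathcal K(h,t)\ll T^{d/2+b}Y^{d-1+\varepsilon}\sum_{q\leq Y}q^{-1/2}(h,q)^{1/2}B(q),$$
uniformly in $|t|\leq T/Y^2$. We have $\sum_{h\leq J}(h,q)^{1/2}\leq J\tau(q)$, and Lemma \ref{bohr} gives $\sum_{q\leq N}B(q)\ll NL^\kappa Y^\varepsilon$ for all $N$. Partial summation completes the proof. \hfill$\square$\\

Let $w$ be a smooth function supported in $[1,4]$ with $w^{(j)}\ll_j1$, and put
\begin{equation}\label{SY}
S(Y)=\sum_mr(m)c(m),\qquad c(u)=w(u/Y^2)e(R\sqrt u).
\end{equation}

\begin{lemma}\label{low}
In the range \eqref{Yrange} we have $S(Y)\ll Y^{(d+1)/2}R^{1/2-\delta+\varepsilon}$.
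\end{lemma}

\textbf{Proof.} Let $r^\sharp(m)$ and $r^\flat(m)$ be the Fourier coefficients of $\Theta^\sharp$ and $\Theta^\flat$, and split $S(Y)=S^\sharp+S^\flat$ accordingly. By Poisson summation,
$$S^\sharp=\int_\R\Theta^\sharp(x)\widehat c(x)\dd x,\qquad\widehat c(x)=Y^2\int w(u)e(RY\sqrt u-Y^2ux)\dd u.$$
The second derivative test gives $\widehat c(x)\ll Y^2(RY)^{-1/2}$. For $x\notin[U/8,U]$, where $U=R/Y$, partial integration gives $\widehat c(x)\ll Y^2(RY+Y^2|x|)^{-A}$, so these $x$ make a negligible contribution. Now \eqref{L1} yields
$$S^\sharp\ll Y^2(RY)^{-1/2}\cdot UY^{d/2}R^{-\delta+\varepsilon}=Y^{(d+1)/2}R^{1/2-\delta+\varepsilon}.$$
This finishes the proof in case (i).

In the other two cases we apply van der Corput's inequality to $z_m=r^\flat(m)c(m)$ with $J=\lceil HY/R\rceil\ll Y^2$ shifts. It states that
\begin{equation}\label{vdc}
|S^\flat|^2\ll\frac{Y^2}{J}\sum_{0\leq h<J}\Big|\sum_mz_{m+h}\overline{z_m}\Big|.
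\end{equation}
For $h=0$ the inner sum is $O(Y^dL^\kappa)$ by \eqref{L2} and Parseval's formula.

Terms with $h\geq1$ occur only if $J\geq2$, and then $J\leq2HY/R$. The function $\varphi_h(u)=c(u)\overline{c(u-h)}$ is supported in $[Y^2,4Y^2]$, and it satisfies $\varphi_h^{(j)}\ll_j(H/Y^2)^j$ because $Rh/Y\ll H$. By Fourier inversion and Parseval's formula,
$$\sum_mz_{m+h}\overline{z_m}=\int_\R\widehat{\varphi_h}(t)\mathcal K(h,t)\dd t.$$
Let $T=HR^\varepsilon$. The range $|t|>T/Y^2$ is negligible. Since $\|\varphi_h\|_2\ll Y$, the integral of $|\widehat{\varphi_h}|$ over the remaining range is $O(T^{1/2})$. By Lemma \ref{shifted} and \eqref{Yrange}, the terms $h\geq1$ contribute
$$\ll R^\varepsilon\,\frac{HY}{R}H^{(d+1)/2+b}L^\kappa Y^{d-1/2}\ll R^\varepsilon Y^dL^\kappa\Big(\frac{H^{d+4+2b}}{R}\Big)^{1/2}\ll R^\varepsilon Y^dL^\kappa$$
to the sum in \eqref{vdc}, by our choice of $H$. Hence $|S^\flat|^2\ll R^{1+\varepsilon}Y^{d+1}L^\kappa/H$, and we conclude by \eqref{par2}. \hfill$\square$

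\section{Points on a quadric and high frequencies}

We begin with the \textbf{proof of Theorem \ref{thm4}}. Summing a geometric series, we may restrict to $Q/2<q\leq Q$. For $z=(q,p,p',m)\in\Z\times\Z^d\times\Z^d\times\Z$ define the linear functions
$$g=p-q\ell\alpha,\qquad g'=p'-qk\alpha,\qquad s=\langle\alpha,kp+\ell p'\rangle-qk\ell|\alpha|^2-m.$$
They satisfy the identities
\begin{equation}\label{identities}
\langle p,p'\rangle-qm=\langle g,g'\rangle+qs,\qquad kp-\ell p'=kg-\ell g'.
\end{equation}
To a solution of \eqref{system} we attach the point $z$ with $m=\langle p,p'\rangle/q$. By \eqref{identities} it satisfies
$$|g|,|g'|\leq\eta,\qquad |Qs|\leq2\eta^2,\qquad|kp-\ell p'|\leq2K\eta.$$
We can therefore divide these points into $O((1+\eta)^{2d+2}(1+K\eta)^d)$ classes such that, within each class, the integer vector $kp-\ell p'$ is constant and each of $g$, $g'$, $Qs$ ranges over a set of diameter at most $1/2$. It suffices to show that a class has $O((KQ)^{1/(\nu+1)})$ members.

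Let $(q,p,p',m)$ now denote the \emph{difference} of two members of one class. By \eqref{identities}, the integer $\langle p,p'\rangle-qm$ has absolute value at most $1/4+1/4$, so it vanishes. We also have $kp=\ell p'$, and hence
\begin{equation}\label{cone}
k|p|^2=\ell qm.
\end{equation}
If $q=0$, then $p=p'=0$ and the two members come from the same solution. So distinct members have distinct first coordinates.

Let $z_1,z_2$ be the differences between two members and a third one. Then \eqref{cone} holds for $z_1$, $z_2$ and $z_1-z_2$, so that $2k\langle p_1,p_2\rangle=\ell(q_1m_2+q_2m_1)$. It follows that
$$k|q_2p_1-q_1p_2|^2=\ell\big(q_2^2q_1m_1+q_1^2q_2m_2-q_1q_2(q_1m_2+q_2m_1)\big)=0.$$
Thus the components $(q,p)$ of all differences are integer multiples of one primitive vector $(q_0,p_0)$ with $q_0\geq1$.

If the class has $n+1\geq2$ members, then one of these multipliers is at least $n$. Therefore $nq_0\leq Q$ and $n|p_0-q_0\ell\alpha|\leq1/2$. By \eqref{dio} we obtain
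$$n\ll(Kq_0)^{1/\nu}\leq(KQ/n)^{1/\nu},$$
that is, $n\ll(KQ)^{1/(\nu+1)}$. \hfill$\square$\\

Let $Z=R^\varepsilon$ and $\mathfrak m=\{x\in[0,1):\hgt_R(x)\leq L\}$. For $\ell\in\mathbb{N}$ define
$$\mathcal N(\ell)=\int_{\mathfrak m}\ \sum_{\substack{u\in\Z^d,\ |u|\leq12R\\ \|xu-\ell\alpha\|\leq Z/R}}\frac{\dd x}{(1+H\|\langle u,\alpha\rangle\|)^2},$$
where for a real number $\|\cdot\|$ is the distance to $\Z$. The next lemma shows that on average $\mathcal N(\ell)$ is hardly larger than its expected size $1/H$.

\begin{lemma}\label{count}
In cases {\rm (ii)} and {\rm (iii)} we have $\sum_{1\leq\ell\leq2H}\mathcal N(\ell)\ll R^\varepsilon L^\kappa$.
\end{lemma}

\textbf{Proof.} The function
$$\phi(y)=\Big(\frac{\sin\pi y}{y}\Big)^2+\Big(\frac{\cos\pi y}{y+1/2}\Big)^2$$
is at least $(1+|y|)^{-2}$, and $\widehat\phi$ is bounded and supported in $[-1,1]$. Hence
\begin{equation}\label{fejer}
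(1+H\|y\|)^{-2}\leq\Phi(y):=\sum_{n\in\Z}\phi(H(y+n))=\frac1H\sum_{|k|\leq H}\widehat\phi\Big(\frac kH\Big)e(ky).
\end{equation}

For $\Lambda\leq\min(L,R)$ let $\mathcal N_\Lambda(\ell)$ be the contribution of those $x$ with $\Lambda\leq\hgt_R(x)<2\Lambda$. Write $x=a/q+t$ with $(a,q)=1$ and $\Lambda_*:=\Lambda_R(q,t)\in[\Lambda,2\Lambda)$. Suppose that $|xu-n-\ell\alpha|\leq Z/R$ with $n\in\Z^d$. Then $p=au-qn$ satisfies
$$u\equiv\bar ap\ ({\rm mod}\ q),\qquad\Big|tu+\frac{p-q\ell\alpha}{q}\Big|\leq\frac ZR.$$
If also $|u|\leq12R$, then $\Psi_p(u)\gg1$, where
$$\Psi_p(u)=\exp\Big(-\frac\pi{Z^2}\Big(\frac{|u|^2}{R^2}+R^2\Big|tu+\frac{p-q\ell\alpha}q\Big|^2\Big)\Big).$$
The functions $\Psi_p$ and $\Phi$ are non-negative and independent of $a$. We may thus let $\bar a$ run over \emph{all} residues $b$ modulo $q$, getting
\begin{equation}\label{positive}
\mathcal N_\Lambda(\ell)\ll\sum_q\int_{\Lambda\leq\Lambda_*<2\Lambda}\ \sum_{p\in\Z^d}\ \sum_{b\,({\rm mod}\,q)}\ \sum_{u\equiv bp\,({\rm mod}\,q)}\Psi_p(u)\Phi(\langle u,\alpha\rangle)\dd t.
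\end{equation}

We insert \eqref{fejer}. By Poisson summation and orthogonality,
$$\sum_{b\,({\rm mod}\,q)}\ \sum_{u\equiv bp\,({\rm mod}\,q)}\Psi_p(u)e(k\langle u,\alpha\rangle)=q^{1-d}\sum_{\substack{p'\in\Z^d\\ q\mid\langle p,p'\rangle}}\widehat{\Psi_p}\Big(\frac{p'}q-k\alpha\Big).$$
Completing the square, we find $u_0\in\R^d$ with
$$\Psi_p(u)=\exp\Big(-\frac{\pi\Lambda_*^2|p-q\ell\alpha|^2}{Z^2}-\frac{\pi|u-u_0|^2}{(Zq\Lambda_*)^2}\Big),$$
and therefore
$$\Big|\widehat{\Psi_p}\Big(\frac{p'}q-k\alpha\Big)\Big|=(Zq\Lambda_*)^d\exp\Big(-\pi\Lambda_*^2\Big(\frac{|p-q\ell\alpha|^2}{Z^2}+Z^2|p'-qk\alpha|^2\Big)\Big).$$
By \eqref{arc} we have $q\leq R/\Lambda$ and $|t|\leq1/(qR\Lambda)$ in \eqref{positive}. Up to a negligible error we obtain
\begin{equation}\label{reduced}
\sum_{\ell\leq2H}\mathcal N_\Lambda(\ell)\ll\frac{R^\varepsilon\Lambda^{d-1}}{HR}\sum_{|k|\leq H}\ \sum_{\ell\leq2H}D(k,\ell),
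\end{equation}
where $D(k,\ell)$ is the number of solutions to \eqref{system} with $Q=R/\Lambda$ and $\eta=Z^2/\Lambda$. Here we allow $k=0$.

If we ignore the divisibility condition, then the divisor bound and Lemma \ref{bohr} give
$$\sum_{\ell\leq2H}D(k,\ell)\ll R^\varepsilon\,\#\Big\{1\leq n\leq\frac{2HR}\Lambda:\|n\alpha\|\leq\frac{Z^2}\Lambda\Big\}\ll HR^{1+\varepsilon}\Lambda^{-1-\nu}.$$
So every single $k$ contributes $O(R^\varepsilon\Lambda^{d-2-\nu})$ to \eqref{reduced}. We use this for $k=0$, and for all $k$ if $\Lambda\geq H$. In both situations the total is $\ll R^\varepsilon\Lambda^{d-1-\nu}\ll R^\varepsilon L^\kappa$.

If $\Lambda<H$ and $k\neq0$, then Theorem \ref{thm4} gives
$$D(k,\ell)\ll R^\varepsilon(H/\Lambda)^d(HR)^{1/(\nu+1)}.$$
By \eqref{par2}, these terms contribute $\ll R^{\varepsilon-1}H^{d+1}(HR)^{1/(\nu+1)}\leq R^\varepsilon$ to \eqref{reduced}. There are $O(\log R)$ values of $\Lambda$, and the lemma follows. \hfill$\square$\\

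Let $W$ be a fixed smooth function supported in $1\leq|x|\leq4$. The precise version of \eqref{sketch} is
\begin{equation}\label{IX}
I(X)=\frac1X\int_\R W\Big(\frac xX\Big)\theta(x)e(-R^2x)\dd x.
\end{equation}

\begin{lemma}\label{high}
For $X\geq H$ we have $I(X)\ll R^{d/2-\delta+\varepsilon}$.
\end{lemma}

\textbf{Proof.} The contribution of $\theta^\sharp$ is acceptable by \eqref{L1}, which settles case (i). In the other cases let $I^\flat$ be the contribution of $\theta^\flat$. We average the integral over the translations $x\mapsto x+M$, $1\leq M\leq H$. The new integrand is supported in $|x|\leq5X$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{vdc2}
\begin{split}
|I^\flat|^2&\ll\frac1H\sum_{0\leq M<H}|C(M)|,\\
C(M)&=\frac1X\int_\R W_M\Big(\frac xX\Big)\theta^\flat(x+M)\overline{\theta^\flat(x)}\dd x,
\end{split}
\end{equation}
where $W_M(x)=W(x+M/X)\overline{W(x)}$. By \eqref{L2} we have $C(0)\ll R^dL^\kappa$.

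Let $M\geq1$. Since $\hgt_R$ has period $1$,
$$C(M)=\frac1X\int_{\mathfrak m}\sum_{n\in\Z}W_M\Big(\frac{x+n}X\Big)\theta(x+n+M)\overline{\theta(x+n)}\dd x.$$
We open the two theta sums with variables $v$ and $v-u$, so that $|u|\leq6R$. Modulo $1$, the phase is
\begin{equation*}
\begin{split}
&M|v-\alpha|^2+(x+n)\big(2\langle u,v\rangle-|u|^2-2\langle u,\alpha\rangle\big)\\
&\qquad\equiv\langle v,2xu-2M\alpha\rangle-n\langle2u,\alpha\rangle+(\text{terms independent of $v$ and $n$}).
\end{split}
\end{equation*}
Thus the sums over $n$ and $v$ separate. By Poisson summation they satisfy
$$\sum_nW_M\Big(\frac{x+n}X\Big)e(-n\langle2u,\alpha\rangle)\ll\frac{X}{(1+X\|\langle2u,\alpha\rangle\|)^2}$$
and
$$\sum_vf\Big(\frac{v-\alpha}R\Big)f\Big(\frac{v-u-\alpha}R\Big)e(\langle v,2xu-2M\alpha\rangle)\ll\frac{R^d}{(1+R\|2xu-2M\alpha\|)^A}.$$
We use $X\geq H$, and by positivity we replace $2u$ with an arbitrary integer vector of length at most $12R$. Up to a negligible error this shows that $C(M)\ll R^d\mathcal N(2M)$. Lemma \ref{count} and \eqref{vdc2} now give $|I^\flat|^2\ll R^{d+\varepsilon}L^\kappa/H$, and we conclude by \eqref{par2}. \hfill$\square$

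\section{The smoothed counting function}

Let $N(\lambda)=\#\{v\in\Z^d:|v-\alpha|^2\leq\lambda\}$ for $\lambda\in\R$. Fix an even smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\rho=\widehat\chi$. This is a Schwartz function with integral $1$, all of whose higher moments vanish. For $X\geq1$ we define
$$N_X(\lambda)=\int_\R N\Big(\lambda+\frac sX\Big)\rho(s)\dd s.$$

\begin{lemma}\label{smooth}
For $R\leq X_1\leq R^{3d}$ we have $N_{X_1}(R^2)=V_dR^d+O(R^{d/2-\delta+\varepsilon})$.
\end{lemma}

\textbf{Proof.} Choose $X_0\in[H,2H)$ such that $X_1/X_0$ is a power of $2$. For $X\geq X_0$ we have
$$N_{2X}(R^2)-N_X(R^2)=\sum_v\psi\big(X(|v-\alpha|^2-R^2)\big),$$
where
$$\psi(y)=-\int_y^{2y}\rho(s)\dd s=\int_\R W(x)e(xy)\dd x,\qquad W(x)=\frac{\chi(x)-\chi(x/2)}{2\pi ix}.$$
Since $\psi$ is a Schwartz function, we can insert the factor $f((v-\alpha)/R)$ at the cost of a negligible error. The sum then becomes the integral $I(X)$ in \eqref{IX}. Applying Lemma \ref{high} to $O(\log R)$ values of $X$, we obtain
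$$N_{X_1}(R^2)=N_{X_0}(R^2)+O(R^{d/2-\delta+\varepsilon}).$$

In $N_{X_0}(R^2)$ we replace $\rho(s)$ with $\rho(s)\chi(s/R)$, again with a negligible error, and apply Poisson summation in $v$. Write $\lambda=R^2+s/X_0$. By Taylor's formula and the vanishing of the moments, the zero frequency contributes $V_dR^d+O(1)$. At a frequency $n$ with $|n|^2=m\geq1$, the Fourier transform of the ball of radius $\sqrt\lambda$ is $(\lambda/m)^{d/4}J_{d/2}(2\pi\sqrt{m\lambda})$. For $z\geq1$ the Bessel function has the standard representation
$$J_{d/2}(2\pi z)=z^{-1/2}\sum_\pm e(\pm z)B_\pm(z),\qquad z^jB_\pm^{(j)}(z)\ll_j1.$$
Hence
\begin{equation}\label{voronoi}
N_{X_0}(R^2)=V_dR^d+R^{\frac{d-1}2}\sum_\pm\sum_{m\geq1}\frac{r(m)}{m^{(d+1)/4}}e(\pm R\sqrt m)w_\pm(m)+O(1)
\end{equation}
with
$$w_\pm(m)=\int_\R\Big(\frac\lambda{R^2}\Big)^{\frac{d-1}4}B_\pm(\sqrt{m\lambda})\,e\big(\pm\sqrt m(\sqrt\lambda-R)\big)\rho(s)\chi\Big(\frac sR\Big)\dd s.$$
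On $|s|\leq2R$, the function $s\mapsto RX_0(\sqrt\lambda-R)$ vanishes at $0$, has derivative $\asymp1$, and has bounded higher derivatives. Differentiating under the integral sign and integrating by parts in $s$, we find that
$$m^jw_\pm^{(j)}(m)\ll_{j}\Big(1+\frac{\sqrt m}{RH}\Big)^{-A}.$$

We apply a smooth dyadic partition of unity to the $m$-sum in \eqref{voronoi}, with pieces supported in $[Y^2,4Y^2]$. The pieces with $Y>HR^{1+\varepsilon}$ are negligible, and those with $Y<2$ contribute $O(R^{(d-1)/2})$. Since $r(m)$ is real, each of the $O(\log R)$ other pieces equals $R^{(d-1)/2}Y^{-(d+1)/2}$ times a sum of the form \eqref{SY} or its complex conjugate. By Lemma \ref{low} it is $O(R^{d/2-\delta+\varepsilon})$. \hfill$\square$

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

For the \textbf{proof of Theorem \ref{thm2}} it remains to remove the smoothing. Let $\rho_0\geq0$ be a Schwartz function with integral $1$ whose Fourier transform is supported in $[-1,1]$. Then $\rho*\rho_0=\rho_0$, so that
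$$\int_\R N\Big(\lambda+\frac sX\Big)\rho_0(s)\dd s=\int_\R N_X\Big(\lambda+\frac sX\Big)\rho_0(s)\dd s.$$
We take $X=R^{2d}$ and $\lambda=R^2\pm R^{-d}$. Both $N$ and $N_X$ grow polynomially, so the range $|s|>R^d$ is negligible on either side. For $|s|\leq R^d$ we apply Lemma \ref{smooth} with $(\lambda+s/X)^{1/2}$ in place of $R$. This shows that the right hand side is $V_dR^d+O(R^{d/2-\delta+\varepsilon})$. As $N$ is monotonic, the left hand side is at least $N(R^2)-O(1)$ for the upper sign, and at most $N(R^2)+O(1)$ for the lower sign. Therefore
\begin{equation}\label{final}
P(R)\ll R^{d/2-\delta+\varepsilon}
\end{equation}
in each of the cases (i), (ii), (iii). The last two are the statement of the theorem. \hfill$\square$\\

We turn to the \textbf{proof of Theorem \ref{thm1}}. Condition \eqref{dio} holds, with a suitable $c_0$, for every $0<\nu<1/\omega(\alpha)$, and $\nu=0$ is always permitted. If $1/\omega(\alpha)>(d-4)/2$, then Theorem \ref{thm2} applies and gives $\sigma(\alpha)<d/2$.

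Now suppose that $1/\omega(\alpha)\leq(d-4)/2$. Then we are in case (i), where \eqref{final} reads $P(R)\ll R^{d-2-\nu+\varepsilon}$. Hence $\sigma(\alpha)\leq d-2-1/\omega(\alpha)$.

For the reverse inequality let $0<w<\omega(\alpha)$. There are arbitrarily large $q$ and $p\in\Z^d$ with $|q\alpha-p|\leq q^{-w}$. Put $R=q^w/10$. For $v\in\Z^d$ with $|v|\leq R$, the number
$$|v-\alpha|^2=|\alpha|^2+\frac{q|v|^2-2\langle v,p\rangle}{q}-\frac{2\langle v,q\alpha-p\rangle}{q}$$
lies within $1/(5q)$ of $|\alpha|^2+q^{-1}\Z$. For large $R$, all $v$ with $|v-\alpha|\leq R/2$ satisfy $|v|\leq R$. So $N(\lambda)$ is constant on a subinterval of $[R^2/8,R^2/4]$ of length $1/(2q)$. On this interval $V_d\lambda^{d/2}$ increases by $\gg R^{d-2}/q$. At one of the endpoints we therefore have $|P(\sqrt\lambda)|\gg R^{d-2-1/w}$. Letting $w\to\omega(\alpha)$, we obtain
$$\sigma(\alpha)=d-2-\frac1{\omega(\alpha)}\geq\frac d2.$$
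This completes the proof. \hfill$\square$\\

To deduce \textbf{Corollary \ref{cor3}}, note first that $\omega(\alpha)=\infty$ if $r=0$. Otherwise we may assume that $1,\alpha_1,\ldots,\alpha_r$ are linearly independent over $\Q$. The remaining coordinates are rational linear combinations of these numbers, so $\omega(\alpha)=\omega(\alpha_1,\ldots,\alpha_r)$. Schmidt's theorem \cite{Sc2} states that this exponent equals $1/r$ for algebraic numbers that are, together with $1$, linearly independent over $\Q$. We now apply Theorem \ref{thm1}, and for $r=d$ we apply Theorem \ref{thm2} with $\nu=d-1$.

Finally, \textbf{Corollary \ref{cor5}} follows by subtraction from Theorem \ref{thm2} with $\nu=d-1$, which gives
$$N(\lambda)=V_d\lambda^{d/2}+O\big(\lambda^{\frac d4-\frac1{4d+16}+\frac\varepsilon2}\big).$$
\hfill$\square$

\end{document}
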